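\documentclass[12pt]{amsart}
\usepackage[text={15cm,22.8cm},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Td}{{\mathbb{T}^d}}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dO}{{\partial\Omega}}
\renewcommand{\a}{\mathbf{a}}
\renewcommand{\bar}{\overline}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A short proof of sharp boundary layer estimates]{A short proof of sharp boundary layer estimates in periodic homogenization}
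\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Armstrong, Kuusi, Mourrat and Prange on periodic elliptic systems with oscillating Dirichlet data. The argument treats all normal directions alike, with no Diophantine condition and no decomposition of the boundary. It also strengthens the theorem: the homogenized boundary condition is Lipschitz, and the convergence rate is sharp in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and statement of results}

This paper concerns the limit $\ep\to0$ in the boundary value problem
\begin{equation}
\label{e.osc}
\left\{
\begin{aligned}
&-\nabla\cdot\left(\a\left(\tfrac x\ep\right)\nabla u^\ep\right)=0 && \text{in } \Omega,\\
&u^\ep(x)=g\left(x,\tfrac x\ep\right) && \text{on } \dO,
\end{aligned}
\right.
\end{equation}
for an unknown $u^\ep:\Omega\to\R^L$. We suppose that $d\geq2$ and that
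\begin{equation}
\label{e.domain}
\Omega\subseteq\R^d \ \text{is bounded, smooth and uniformly convex,}
\end{equation}
so that the principal curvatures of $\dO$ are positive. We regard $\a(y)$ as a linear map on $\R^{d\times L}$, not necessarily symmetric, and require that, for some $\lambda\in(0,1)$,
\begin{equation}
\label{e.ellip}
\lambda|p|^2\leq p:\a(y)p\leq\lambda^{-1}|p|^2\qquad\forall p\in\R^{d\times L},\ y\in\R^d.
\end{equation}
The coefficients and the data are smooth and periodic in $y$: with $\Td=\R^d/\Z^d$,
\begin{equation}
\label{e.smooth}
\a\in C^\infty(\Td)\qquad\text{and}\qquad g\in C^\infty(\dO\times\Td;\R^L).
\end{equation}

Problems of this type govern the boundary layers in two-scale expansions~\cite{BLP,MV}. They are delicate because a tangent plane to $\dO$ may be periodic, nearly resonant or far from resonant with respect to $\Z^d$, and the thickness of the layer varies accordingly. G\'erard-Varet and Masmoudi~\cite{GVM1,GVM2} showed that $u^\ep$ nevertheless converges, at an algebraic rate, to the solution of
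\begin{equation}
\label{e.hom}
\left\{
\begin{aligned}
&-\nabla\cdot\left(\bar\a\nabla\bar u\right)=0 && \text{in } \Omega,\\
&\bar u=\bar g && \text{on } \dO,
\end{aligned}
\right.
\end{equation}
where $\bar\a$ is the homogenized tensor and $\bar g$ is a bounded function. The theorem of Armstrong, Kuusi, Mourrat and Prange~\cite[Theorem~1]{AKMP} asserts that, for all $q\in[2,\infty)$ and $\delta>0$,
\begin{equation}
\label{e.AKMP}
\|u^\ep-\bar u\|_{L^q(\Omega)}^q\leq C\ep^{\min\{1,\frac{d-1}3\}-\delta},
\end{equation}
that $\bar g\in W^{s,1}(\dO)$ for all $s<\frac23$ if $d=2$, and that $\nabla\bar g\in L^{\frac{2(d-1)}3,\infty}(\dO)$ if $d>2$. Shen and Zhuge replaced $\frac{d-1}3$ by $\frac{d-1}2$ in~\eqref{e.AKMP}, see~\cite{SZ1}, and later proved that $\bar g\in W^{1,r}(\dO)$ for all $r<\infty$, see~\cite{SZ2}. Zhuge~\cite{Z} treated domains of finite type, and Feldman and Zhang~\cite{FZ} obtained the H\"older continuity of $\bar g$ by another method.

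The proofs of the rates in~\cite{AKMP,SZ1,Z} have a common design. One expands the Poisson kernel using a theorem of Kenig, Lin and Shen~\cite{KLS}, and partitions $\dO$ by a Calder\'on--Zygmund-type construction adapted to the Diophantine constant of the normal. On each piece one flattens the boundary and applies a quantitative ergodic theorem. The Diophantine constant is followed through the half-space estimates and through the summation of the local errors. Our purpose is to show that all of this can be avoided, and that the conclusion then improves.

\begin{theorem}
\label{t.main}
Under assumptions~\eqref{e.domain}, \eqref{e.ellip} and~\eqref{e.smooth}, there is a Lipschitz function $\bar g:\dO\to\R^L$ with the following property. For each $q\in[2,\infty)$ there is $C(q,d,L,\lambda,\a,g,\Omega)<\infty$ such that, for all $\ep\in(0,1]$, the solutions of~\eqref{e.osc} and~\eqref{e.hom} satisfy
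\begin{equation}
\label{e.main}
\|u^\ep-\bar u\|_{L^q(\Omega)}^q\leq C\E(\ep),
\qquad\text{where}\quad
\E(\ep):=
\begin{cases}
\ep\log(2+\ep^{-1}) & \text{if } d=2,\\
\ep & \text{if } d\geq3.
\end{cases}
\end{equation}
\end{theorem}

Every assertion of~\cite[Theorem~1]{AKMP} follows at once. As far as we know, the Lipschitz bound, the removal of $\delta$ and the exponent in $d=2$ are new. The rate $\E(\ep)$ cannot be improved; see Remark~\ref{r.sharp}. Apart from classical elliptic theory and the cell correctors, the proof relies on one result only, the Poisson kernel bound of Avellaneda and Lin recalled in~\eqref{e.AL}, which the earlier proofs also use.

\smallskip

We argue by duality. Let $v$ solve the adjoint homogenized problem with right side $f\in L^2(\Omega)$ and zero boundary values. Testing~\eqref{e.osc} with the two-scale expansion of $v$ turns $\int_\Omega u^\ep\cdot f$ into a boundary integral, up to $O(\ep^{1/2})$. The only unknown quantity in this integral is the conormal derivative of $\ep u^\ep$. At every boundary point it agrees, again up to $O(\ep^{1/2})$, with the one given by the problem in the tangent half-space. We are thus led to integrals of the form
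\[
\int_\dO K\left(x,\tfrac x\ep\right)\psi(x),\qquad \psi\in H^{1/2}(\dO),
\]
with $K$ periodic in its second variable. The mean of $K$ defines $\bar g$. Each of the other Fourier modes is estimated by one integration by parts on the curved surface $\dO$.

For this we need the half-space problem to depend regularly on its normal direction. The main observation is that the gradient of the boundary layer is \emph{integrable in the depth variable, uniformly over all directions} (Proposition~\ref{p.half}). For the Laplacian, a mode of tangential frequency $\mu>0$ has a gradient of size $\mu e^{-\mu t}$ at depth $t$. The decay degenerates as $\mu\to0$, which is the small divisor problem, but the integral in $t$ does not depend on $\mu$. An energy comparison carries this over to periodic systems, and Green's formula then gives Lipschitz dependence on the normal.

\smallskip

Several ingredients are borrowed. The test function is Tartar's~\cite{MT}; for the use of duality and of $H^{-1/2}(\dO)$ in related error estimates, see~\cite{MV,Gr}. Fourier expansion followed by integration by parts on $\dO$ is the method of Aleksanyan, Shahgholian and Sj\"olin~\cite{ASS} for non-oscillating operators. The lifting of the half-space problem to a cylinder, its solution by energy methods and the study of the energy beyond a given depth come from~\cite{GVM1,GVM2}. The form of the lifting with depth-independent coefficients, and its Dirichlet-to-Neumann map, appear in the work of Moskow~\cite{M}. Shen and Zhuge~\cite{SZ2} used the maximum principle to bound the lifted solution and its first derivatives. Frequency decompositions have also been used for quasiperiodic coefficients with arbitrary frequencies~\cite{NWXZ}. Our comparison with the tangent half-space adapts the proof of~\cite[Proposition~5.1]{AKMP}, which we need only at the point of tangency. Finally, our formula for $\bar g$ is a transposed form of those in~\cite{P,AKMP}.

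\subsection{Notation and background}

A matrix $F\in\R^{d\times L}$ has rows $F_1,\dots,F_d\in\R^L$, and $F:F':=\sum_\alpha F_\alpha\cdot F'_\alpha$. If $\eta\in\R^d$ and $z\in\R^L$, then $\eta\cdot F:=\sum_\alpha\eta_\alpha F_\alpha$, and $\eta\otimes z$ is the matrix with rows $\eta_\alpha z$. The rows of $\nabla u$ are the $\partial_\alpha u$. We write $n(x)$ for the \emph{inner} unit normal at $x\in\dO$ and $\langle\cdot\rangle$ for the mean over $\Td$. Surface integrals are taken with respect to $\Hd$. We extend $g$ smoothly to $\R^d\times\Td$. Constants $C$ may depend on $(d,L,\lambda,\a,g,\Omega)$ and may change from line to line.

Let $\a^*$ be the transpose of $\a$. For $p\in\R^{d\times L}$, the adjoint corrector $\chi_p^*\in C^\infty(\Td;\R^L)$ is the function of mean zero for which the flux $F_p:=\a^*(p+\nabla\chi_p^*)$ is divergence free. Both are linear in $p$, and $\langle F_p\rangle=\bar\a^*p$; see~\cite{BLP}.

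The estimate of Avellaneda and Lin~\cite[Theorem~3]{AL} reads as follows. Let $\mathcal O$ be a smooth bounded domain and $\ep\in(0,1]$. If $u\in H^1(\mathcal O;\R^L)$ solves $\nabla\cdot(\a(\frac\cdot\ep)\nabla u)=0$ and has Lipschitz boundary values, then
\begin{equation}
\label{e.AL}
|u(x_0)|\leq C\dist(x_0,\partial\mathcal O)\int_{\partial\mathcal O}\frac{|u(x)|}{|x-x_0|^d}\qquad\forall x_0\in\mathcal O,
\end{equation}
where $C$ depends only on $d$, $L$, $\lambda$, $\|\a\|_{C^1}$ and $\mathcal O$. By translation and scaling, one constant serves for $\ep=1$ and all balls of radius at least one.

We use~\eqref{e.AL} only for convex $\mathcal O$. In that case $\Hd(\partial\mathcal O\cap B_r(x_0))\leq C(d)r^{d-1}$, and summing over dyadic annuli gives
\begin{equation}
\label{e.annuli}
\int_{\partial\mathcal O\setminus B_r(x_0)}|x-x_0|^{-d}\leq\frac Cr,
\qquad
\int_{\partial\mathcal O\cap B_r(x_0)}|x-x_0|^{2-d}\leq Cr.
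\end{equation}
In particular, \eqref{e.AL} implies
\begin{equation}
\label{e.agmon}
\|u\|_{L^\infty(\mathcal O)}\leq C\|u\|_{L^\infty(\partial\mathcal O)}.
\end{equation}

\subsection{Outline of the paper}

Section~\ref{s.osc} contains the oscillatory integral estimate. The half-space problem is studied in Section~\ref{s.half} and compared with~\eqref{e.osc} in Section~\ref{s.flux}. In Section~\ref{s.error} we define $\bar g$ and prove Theorem~\ref{t.main}.

\section{Oscillatory integrals on the boundary}
\label{s.osc}

We begin by bounding a plane wave in $H^{-1/2}(\dO)$. This is the only place where we use that the curvatures do not vanish.

\begin{proposition}
\label{p.osc}
There exist $s_0(\Omega)>0$ and $C(\Omega)<\infty$ such that, for every $\xi\in\partial B_1$, $s\in(0,s_0]$ and $\psi\in H^{1/2}(\dO;\mathbb C)$,
\[
\left|\int_\dO e^{i\xi\cdot x/s}\,\psi(x)\right|\leq C\E(s)^{1/2}\|\psi\|_{H^{1/2}(\dO)}.
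\]
\end{proposition}

\begin{proof}
By extension and density, we may take $\psi\in C^\infty(\bar\Omega)$ with $\|\psi\|_{H^1(\Omega)}\leq1$. Let $\nabla_T$ be the tangential gradient, and define on $\dO$
\[
\tau:=\nabla_T(\xi\cdot x)=\xi-(\xi\cdot n)n,\qquad
\rho:=(|\tau|^2+s)^{1/2},\qquad \ell:=\frac s\rho,\qquad b:=\frac s{\rho^2}.
\]
Then $b\leq1$, $\ell\leq s^{1/2}$ and $|\nabla_T\rho|\leq C$, whence $|\nabla_T\ell|+|\nabla_T\cdot(b\tau)|\leq Cb$.

\smallskip

\emph{Step 1.} We integrate by parts. Since $e^{i\xi\cdot x/s}=b(1-i\tau\cdot\nabla_T)e^{i\xi\cdot x/s}$ and $|b\tau|\leq\ell$, every $\phi\in C^1(\dO)$ satisfies
\begin{equation}
\label{e.ibp}
\left|\int_\dO e^{i\xi\cdot x/s}\phi\right|\leq C\int_\dO\big(\ell|\nabla_T\phi|+b|\phi|\big).
\end{equation}
Fix $s_0\leq e^{-3}$ so small that $(x,t)\mapsto x+tn(x)$ embeds $\dO\times[0,s_0^{1/2}]$ in $\bar\Omega$. Set
\[
\phi(x):=\int_0^1\psi\big(x+r\ell(x)n(x)\big)\,dr,
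\qquad
G(x):=\bigg(\int_0^{s_0^{1/2}}|\nabla\psi(x+tn(x))|^2\,dt\bigg)^{1/2}.
\]
Then $\|G\|_{L^2(\dO)}\leq C$. By the chain rule and the Cauchy--Schwarz inequality,
\[
|\psi-\phi|+\ell|\nabla_T\phi|\leq C\int_0^{\ell}|\nabla\psi(x+tn(x))|\,dt\leq C\ell^{1/2}G\qquad\text{on }\dO.
\]
Writing $\psi=\phi+(\psi-\phi)$ and using~\eqref{e.ibp}, we obtain
\begin{equation}
\label{e.twoterms}
\left|\int_\dO e^{i\xi\cdot x/s}\psi\right|\leq C\left(\int_\dO\ell\right)^{1/2}+C\int_\dO b|\psi|.
\end{equation}

\smallskip

\emph{Step 2.} We estimate the right side of~\eqref{e.twoterms}. The Gauss map of $\dO$ is a diffeomorphism, so $\Hd(\{|\tau|\leq r\})\leq Cr^{d-1}$. Therefore
\[
\int_\dO\ell\leq Cs\int_0^1\frac{r^{d-2}\,dr}{(r^2+s)^{1/2}}\leq C\E(s).
\]
If $d\geq3$, then likewise $\int_\dO b^2\leq Cs^2\int_0^1r(r^2+s)^{-2}\,dr\leq Cs$. Since $\|\psi\|_{L^2(\dO)}\leq C$, this case is complete.

If $d=2$, then $\int_\dO b\leq Cs^{1/2}$. The Hausdorff--Young and H\"older inequalities for Fourier series on the curve $\dO$ give, for $q\geq3$,
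\[
\|\psi\|_{L^q(\dO)}\leq C\|\psi\|_{H^{1/2}(\dO)}\bigg(\sum_{j\in\Z}(1+|j|)^{-\frac q{q-2}}\bigg)^{\frac12-\frac1q}\leq Cq^{1/2}.
\]
As $b\leq1$, it follows that $\int_\dO b|\psi|\leq Cs^{\frac12-\frac1{2q}}q^{1/2}$. We choose $q=\log(1/s)$.
\end{proof}

\section{Uniform estimates for the half-space problem}
\label{s.half}

Fix $n\in\partial B_1$. On the cylinder $Q:=\Td\times(0,\infty)$, with variables $(\theta,t)$, set $D=D_n:=\nabla_\theta+n\partial_t$ and consider the problem
\begin{equation}
\label{e.lift}
D\cdot\big(\a(\theta)DV\big)=0\quad\text{in }Q,\qquad V(\cdot,0)=\phi.
\end{equation}
For any $z\in\R^d$, the gradient of $v(y):=V(y,(y-z)\cdot n)$ is $DV$ evaluated at $(y,(y-z)\cdot n)$. Thus, if $V$ is a smooth solution of~\eqref{e.lift}, then $v$ solves $\nabla\cdot(\a\nabla v)=0$ in the half-space $\{(y-z)\cdot n>0\}$, with boundary values $\phi$.

In this section $m$ denotes an integer which, like $C$, may increase from line to line and depend on the number of derivatives being estimated. Neither depends on $n$ or on $\phi$.

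\begin{proposition}
\label{p.half}
For every $\phi\in C^\infty(\Td;\R^L)$, problem~\eqref{e.lift} has a solution $V=S_n\phi\in C^\infty(\bar Q;\R^L)$, linear in $\phi$, such that
\begin{align}
\label{e.bounded}
\|V\|_{C^j(\bar Q)}&\leq C\|\phi\|_{C^m}\qquad\text{for each } j\in\N,\\
\label{e.L1}
\int_0^\infty\|DV(\cdot,t)\|_{L^2(\Td)}\,dt&\leq C\|\phi\|_{C^m}.
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1.} We construct $V$. Let $W$ be locally Lipschitz on $\bar Q$, with $W(\cdot,0)=0$ and $DW\in L^2(Q)$. The operator $n\cdot D$ differentiates along the half-lines $t\mapsto(\theta+tn,t)$. The Cauchy--Schwarz and Hardy inequalities on these half-lines give
\begin{equation}
\label{e.hardy}
\sup_{t>0}\,t^{-1/2}\|W(\cdot,t)\|_{L^2(\Td)}+\|t^{-1}W\|_{L^2(Q)}\leq3\|DW\|_{L^2(Q)}.
\end{equation}
Hence the completion $X$ of $C_c^\infty(Q;\R^L)$ in the norm $\|DW\|_{L^2(Q)}$ is a space of functions satisfying~\eqref{e.hardy}. It contains every $W$ as above, because the bound on $t^{-1}W$ allows us to cut off near $t=0$ and $t=\infty$.

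By the Lax--Milgram lemma, there is a unique $V\in e^{-t}\phi+X$ with
\begin{equation}
\label{e.weak}
\int_Q\a DV:DW=0\qquad\forall W\in X.
\end{equation}
Translations in $\theta$ preserve $X$ and commute with $D$. Taking difference quotients in~\eqref{e.weak}, we find by induction on $|\gamma|$ that $\partial_\theta^\gamma(V-e^{-t}\phi)$ belongs to $X$, with norm at most $C\|\phi\|_{C^{|\gamma|+1}}$. In view of~\eqref{e.hardy} and the identity $\partial_t=n\cdot(D-\nabla_\theta)$, this gives
\[
\|\partial_\theta^\gamma\partial_t^jV\|_{L^2(\Td\times(T,T+1))}\leq C(1+T)^{1/2}\|\phi\|_{C^m}\qquad\forall T\geq0,
\]
for $j\in\{0,1\}$ and all $\gamma$. The coefficient of $\partial_t^2V$ in~\eqref{e.lift} is the matrix $z\mapsto n\cdot\a(\theta)(n\otimes z)$, whose inverse is bounded by $\lambda^{-1}$. Solving for $\partial_t^2V$ and differentiating, we extend the last bound to all $j$ by induction. By the Sobolev embedding, $V\in C^\infty(\bar Q)$ and
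\begin{equation}
\label{e.growth}
|\partial_\theta^\gamma\partial_t^jV(\theta,t)|\leq C(1+t)^{1/2}\|\phi\|_{C^m}.
\end{equation}

\smallskip

\emph{Step 2.} We prove~\eqref{e.bounded}. The coefficients in~\eqref{e.lift} do not depend on $t$, so $U:=\partial_t^jV$ solves the same system. Put $A_0:=\|U(\cdot,0)\|_{L^\infty}$. By~\eqref{e.growth}, we have $A_0\leq C\|\phi\|_{C^m}$, and $|U(\theta,t)|\leq A_0+A_1t^{1/2}$ in $Q$ for some finite $A_1$.

Fix $\theta\in\R^d$ and $t>0$, and let $z:=\theta-tn$. For $R>1+t$, the function $v(y):=U(y,(y-z)\cdot n)$ solves $\nabla\cdot(\a\nabla v)=0$ in the ball $B:=B_R(z+Rn)$. The point $\theta$ lies in $B$, at distance $t$ from $\partial B$. For $y\in\partial B$ we thus have $|y-z|\leq2|y-\theta|$, and also $(y-z)\cdot n=|y-z|^2/(2R)$. By~\eqref{e.AL} and summation over dyadic annuli,
\begin{align*}
|U(\theta,t)|=|v(\theta)|
&\leq Ct\int_{\partial B}\frac{A_0+A_1R^{-1/2}|y-\theta|}{|y-\theta|^d}\\
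&\leq CA_0+CA_1tR^{-1/2}\log\frac{4R}t.
\end{align*}
Sending $R\to\infty$ yields $\|U\|_{L^\infty(Q)}\leq C\|\phi\|_{C^m}$.

If $t\geq1$, interior Schauder estimates for $v$ in $B_1(\theta)$ now give, for each $l\in\N$,
\[
|D^l\partial_t^jV(\theta,t)|=|\nabla^lv(\theta)|\leq C\|\phi\|_{C^m}.
\]
Since $\nabla_\theta=D-n\partial_t$, this bounds all derivatives of $V$ for $t\geq1$. For $t\leq1$ we use~\eqref{e.growth}.

\smallskip

\emph{Step 3.} We bound the energy beyond a depth $T>0$. Write
\[
V(\theta,t)=\sum_{k\in\Z^d}V_k(t)e^{2\pi ik\cdot\theta},\qquad
\mu_k:=2\pi|k-(k\cdot n)n|,\qquad c_k:=\sup_{t\geq0}|V_k(t)|,
\]
and $h(t):=\|DV(\cdot,t)\|_{L^2(\Td)}$. We have
\begin{equation}
\label{e.modes}
\sum_kc_k\leq C\|\phi\|_{C^m}\qquad\text{and}\qquad\sum_k\mu_k^2|V_k(t)|^2\leq h(t)^2.
\end{equation}
The first inequality follows from~\eqref{e.bounded} with $j=d+1$. The second holds because $D$ and $\nabla_\theta$ have the same component orthogonal to $n$. For $t\geq T$, define
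\[
Z(\theta,t):=\sum_kV_k(T)\,e^{2\pi ik\cdot(\theta-(t-T)n)}\,e^{-\mu_k(t-T)}.
\]
This function is real and smooth, and equals $V$ at $t=T$. On its $k$-th term, $D$ acts as multiplication by the vector $2\pi i(k-(k\cdot n)n)-\mu_kn$, whose squared length is $2\mu_k^2$. Testing~\eqref{e.weak} with $(V-Z)\mathbf 1_{\{t>T\}}\in X$, we obtain
\begin{equation}
\label{e.tail}
\int_T^\infty h(t)^2\,dt\leq C\int_T^\infty\!\!\int_\Td|DZ|^2=C\sum_k\mu_k|V_k(T)|^2.
\end{equation}

\smallskip

\emph{Step 4.} We prove~\eqref{e.L1}. Let $M\geq1$. If $\mu_kT>M$, then $\mu_k/T\leq\mu_k^2/M$. Hence~\eqref{e.tail} and~\eqref{e.modes} imply
\begin{align*}
\frac1T\int_T^{2T}h(t)\,dt
&\leq C\bigg(\sum_k\frac{\mu_k}T|V_k(T)|^2\bigg)^{1/2}\\
&\leq CM^{-1/2}h(T)+C\sum_kc_k\left(\frac{\mu_k}T\right)^{1/2}\mathbf 1_{\{\mu_kT\leq M\}}.
\end{align*}
We integrate over $T\in(0,R)$. By Fubini's theorem, the integral of the left side is at least $\int_0^Rh(t)\int_{t/2}^tT^{-1}\,dT\,dt$. On the right, the terms with $\mu_k=0$ vanish, and for the others $\int_0^{M/\mu_k}(\mu_k/T)^{1/2}\,dT=2M^{1/2}$, however small $\mu_k$ may be. Thus
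\[
\log2\int_0^Rh\leq CM^{-1/2}\int_0^Rh+CM^{1/2}\sum_kc_k.
\]
The integral $\int_0^Rh$ is finite. We fix $M$, independently of $n$ and $R$, so large that the first term on the right can be absorbed. Letting $R\to\infty$ and using~\eqref{e.modes} gives~\eqref{e.L1}.
\end{proof}

The Dirichlet-to-Neumann map of~\eqref{e.lift} is defined by
\[
N_n\phi:=n\cdot\big(\a\,D_nS_n\phi\big)(\cdot,0).
\]
By~\eqref{e.bounded}, it satisfies, for each $j\in\N$,
\begin{equation}
\label{e.Nbound}
\|N_n\phi\|_{C^j}\leq C\|\phi\|_{C^m}.
\end{equation}
The estimate~\eqref{e.L1} controls its dependence on $n$.

\begin{corollary}
\label{c.lip}
For all $n,n'\in\partial B_1$ and $\phi,\psi\in C^\infty(\Td;\R^L)$,
\[
\big|\big\langle(N_n\phi-N_{n'}\phi)\cdot\psi\big\rangle\big|\leq C|n-n'|\,\|\phi\|_{C^m}\|\psi\|_{C^m}.
\]
\end{corollary}

\begin{proof}
Let $S^*$ and $N^*$ be the operators built from $\a^*$, and set $V:=S_n\phi$, $W:=S_{n'}^*\psi$. We integrate by parts on $\Td\times(0,T)$. By Proposition~\ref{p.half}, the terms at $t=T$ tend to zero along a sequence $T\to\infty$, and so
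\[
\langle N_n\phi\cdot\psi\rangle=-\int_Q\a D_nV:D_nW,\qquad
\langle\phi\cdot N_{n'}^*\psi\rangle=-\int_Q\a D_{n'}V:D_{n'}W.
\]
We have $D_n-D_{n'}=\eta\,\partial_t$ with $\eta:=n-n'$. Subtracting,
\[
\langle\phi\cdot N_{n'}^*\psi\rangle-\langle N_n\phi\cdot\psi\rangle
=\int_Q\Big(\a D_nV:(\eta\otimes\partial_tW)+\a(\eta\otimes\partial_tV):D_{n'}W\Big).
\]
Here $D_nV$ and $D_{n'}W$ are bounded in $L^1(Q)$ by~\eqref{e.L1}, while $\partial_tV$ and $\partial_tW$ are bounded in $L^\infty(Q)$ by~\eqref{e.bounded}. The right side is therefore at most $C|\eta|\|\phi\|_{C^m}\|\psi\|_{C^m}$ in absolute value. The case of equal directions shows that $\langle\phi\cdot N_{n'}^*\psi\rangle=\langle N_{n'}\phi\cdot\psi\rangle$, and the claim follows.
\end{proof}

\section{Two-scale approximation of the boundary flux}
\label{s.flux}

We next show that, at each boundary point, the tangent half-space determines the conormal derivative of $u^\ep$ to leading order. Write $g_x:=g(x,\cdot)$.

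\begin{proposition}
\label{p.flux}
There exist $\ep_0(\Omega)>0$ and $C<\infty$ such that, for every $\ep\in(0,\ep_0]$ and $\bar x\in\dO$,
\[
\left|\ep\,n(\bar x)\cdot\a\left(\tfrac{\bar x}\ep\right)\nabla u^\ep(\bar x)-\big(N_{n(\bar x)}g_{\bar x}\big)\left(\tfrac{\bar x}\ep\right)\right|\leq C\ep^{1/2}.
\]
\end{proposition}

\begin{proof}
Let $n:=n(\bar x)$, $V:=S_ng_{\bar x}$ and $t(x):=(x-\bar x)\cdot n/\ep$. By convexity $t>0$ in $\Omega$, so
\[
r(x):=V\left(\tfrac x\ep,t(x)\right)-u^\ep(x)
\]
solves $\nabla\cdot(\a(\frac\cdot\ep)\nabla r)=0$ in $\Omega$. It suffices to show that $\ep|\nabla r(\bar x)|\leq C\ep^{1/2}$. On $\dO$ we have $|r|\leq C$, by~\eqref{e.bounded}, and
\begin{equation}
\label{e.rdata}
r(x)=t(x)\int_0^1\partial_tV\left(\tfrac x\ep,s\,t(x)\right)ds+g\left(\bar x,\tfrac x\ep\right)-g\left(x,\tfrac x\ep\right).
\end{equation}

\emph{Step 1.} We bound $r$ at a point $x_0\in\Omega\cap B_\ep(\bar x)$. For $x\in\dO$ we have $t(x)\leq C\ep^{-1}|x-\bar x|^2$. Hence~\eqref{e.rdata} and~\eqref{e.bounded} give
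\[
|r(x)|\leq C\ep^{-1}|x-\bar x|^2+C|x-\bar x|\leq C\ep+C\ep^{-1}|x-x_0|^2.
\]
In~\eqref{e.AL} we use this bound where $|x-x_0|<\ep^{1/2}$, and $|r|\leq C$ elsewhere. Since $\dist(x_0,\dO)\leq\ep$, we deduce from~\eqref{e.annuli} that
\[
|r(x_0)|\leq C\ep+C\ep\big(\ep^{-1}\ep^{1/2}+\ep^{-1/2}\big)\leq C\ep^{1/2}.
\]

\emph{Step 2.} We change variables by $x=\bar x+\ep y$, $y\in B_1$. The coefficients $\a(\frac{\bar x}\ep+y)$ are bounded in $C^1$. For $\ep\leq\ep_0$, the rescaled boundary is a graph over the tangent plane, and its height, which is $t$, has $C^2$ norm at most $C\ep$. The function $g(\bar x,\frac{\bar x}\ep+y)-g(\bar x+\ep y,\frac{\bar x}\ep+y)$ also has $C^2$ norm at most $C\ep$. By~\eqref{e.rdata} and~\eqref{e.bounded}, the same is then true of the boundary values of $r$. The boundary Schauder estimate at unit scale and Step~1 yield
\[
\ep|\nabla r(\bar x)|\leq C\|r\|_{L^\infty(\Omega\cap B_\ep(\bar x))}+C\ep\leq C\ep^{1/2}.\qedhere
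\]
\end{proof}

\section{Estimate of the homogenization error}
\label{s.error}

The duality argument will produce the following scalar function, which is linear in $p\in\R^{d\times L}$:
\begin{equation}
\label{e.K}
K_p(x,\theta):=g(x,\theta)\cdot\big(n(x)\cdot F_p(\theta)\big)-\chi_p^*(\theta)\cdot\big(N_{n(x)}g_x\big)(\theta),
\end{equation}
for $x\in\dO$ and $\theta\in\Td$. We expand it as $K_p(x,\theta)=\sum_{k\in\Z^d}K_{p,k}(x)e^{2\pi ik\cdot\theta}$.

\begin{lemma}
\label{l.K}
For each $p$, the function $K_{p,0}$ is Lipschitz on $\dO$, and
\[
\sum_{k\in\Z^d}\|K_{p,k}\|_{C^{0,3/4}(\dO)}<\infty.
\]
\end{lemma}

\begin{proof}
By~\eqref{e.Nbound}, each $\theta$-derivative of $K_p$ is bounded on $\dO\times\Td$. Thus $\|K_{p,k}\|_{L^\infty}$ decays faster than any power of $|k|$. We claim that, for some fixed $m$,
\begin{equation}
\label{e.Klip}
|K_{p,k}(x)-K_{p,k}(x')|\leq C(1+|k|)^m|x-x'|.
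\end{equation}
The first term of~\eqref{e.K} is smooth. For the second we write
\[
N_{n(x)}g_x-N_{n(x')}g_{x'}=N_{n(x)}(g_x-g_{x'})+(N_{n(x)}-N_{n(x')})g_{x'}.
\]
We apply~\eqref{e.Nbound} to the first summand and Corollary~\ref{c.lip} to the second, taking for $\psi$ the real and imaginary parts of $\chi_p^*e^{-2\pi ik\cdot\theta}$. This proves~\eqref{e.Klip}. It follows that the $C^{0,3/4}$ seminorm of $K_{p,k}$ is at most $C(1+|k|)^{3m/4}\|K_{p,k}\|_{L^\infty}^{1/4}$, which is summable.
\end{proof}

\begin{definition}
For $x\in\dO$ and $n=n(x)$, we let $\bar g(x)\in\R^L$ be the vector such that
\begin{equation}
\label{e.gbar}
(n\otimes z):\bar\a\big(n\otimes\bar g(x)\big)=K_{n\otimes z,0}(x)\qquad\forall z\in\R^L.
\end{equation}
\end{definition}

The matrix of this linear system is smooth in $x$, and it is invertible by the ellipticity of $\bar\a$. By Lemma~\ref{l.K} and linearity in $p$, \emph{the function $\bar g$ is Lipschitz}. It remains to establish the rate.

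\begin{proof}[Proof of Theorem~\ref{t.main}]
By~\eqref{e.agmon}, applied to $\a$ and to $\bar\a$, the functions $u^\ep$ and $\bar u$ are bounded uniformly in $\ep$. It is therefore enough to prove~\eqref{e.main} for $q=2$ and $\ep\leq\min\{\ep_0,s_0\}$.

The function $g^\ep(x):=(1-\ep^{-1}\dist(x,\dO))_+\,g(x,\frac x\ep)$ agrees with $u^\ep$ on $\dO$ and is supported in a layer of volume at most $C\ep$. Hence, by the energy estimate,
\begin{equation}
\label{e.energy}
\|g^\ep\|_{L^2(\Omega)}\leq C\ep^{1/2},\qquad
\|\nabla u^\ep\|_{L^2(\Omega)}\leq C\|\nabla g^\ep\|_{L^2(\Omega)}\leq C\ep^{-1/2}.
\end{equation}

Fix $f\in C_c^\infty(\Omega;\R^L)$ with $\|f\|_{L^2(\Omega)}\leq1$, and let $v\in C^\infty(\bar\Omega;\R^L)$ solve
\[
-\nabla\cdot(\bar\a^*\nabla v)=f\quad\text{in }\Omega,\qquad v=0\quad\text{on }\dO.
\]
From now on $p$ runs over the canonical basis of $\R^{d\times L}$, and $v_p:=p:\nabla v$. The $H^2$ estimate and the trace theorem give
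\begin{equation}
\label{e.H2}
\|v_p\|_{H^1(\Omega)}+\|v_p\|_{H^{1/2}(\dO)}\leq C.
\end{equation}
In Steps~1 and~2, the periodic functions $\a$, $\chi_p^*$ and $F_p$ are evaluated at $x/\ep$ whenever they occur as functions on $\bar\Omega$.

\smallskip

\emph{Step 1.} We test~\eqref{e.osc} with $w:=v+\ep\sum_pv_p\chi_p^*$. We have
\[
\a^*\nabla w=\sum_pv_pF_p+\ep\sum_p\a^*(\nabla v_p\otimes\chi_p^*).
\]
Recalling that $n$ points inward and using~\eqref{e.energy} and~\eqref{e.H2}, we get
\begin{align*}
-\sum_p\int_\dO v_p\,\chi_p^*\cdot(\ep\,n\cdot\a\nabla u^\ep)
&=\int_\Omega\nabla u^\ep:\a^*\nabla w\\
&=\sum_p\int_\Omega v_p\nabla u^\ep:F_p+O(\ep^{1/2}).
\end{align*}
Since $F_p$ is divergence free,
\[
\int_\Omega v_p\nabla u^\ep:F_p=-\int_\dO v_p\,u^\ep\cdot(n\cdot F_p)-\int_\Omega(\nabla v_p\otimes u^\ep):F_p.
\]
We combine these identities with Proposition~\ref{p.flux} and the definition~\eqref{e.K} to obtain
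\begin{equation}
\label{e.step1}
-\sum_p\int_\Omega(\nabla v_p\otimes u^\ep):F_p=\sum_p\int_\dO v_p(x)K_p\left(x,\tfrac x\ep\right)+O(\ep^{1/2}).
\end{equation}

\smallskip

\emph{Step 2.} We replace $F_p$ by its mean on the left side of~\eqref{e.step1}. The periodic field $H:=F_p-\bar\a^*p$ has zero mean and zero divergence. Hence $H_\alpha=\sum_\beta\partial_\beta\sigma_{\alpha\beta}$ on $\Td$, where $\sigma_{\alpha\beta}:=\Delta^{-1}(\partial_\beta H_\alpha-\partial_\alpha H_\beta)$ is smooth and antisymmetric in $(\alpha,\beta)$. As $u^\ep-g^\ep\in H^1_0(\Omega)$, integration by parts gives
\[
\int_\Omega\big(\nabla v_p\otimes(u^\ep-g^\ep)\big):H\left(\tfrac x\ep\right)
=-\ep\sum_{\alpha,\beta}\int_\Omega\partial_\alpha v_p\,\partial_\beta(u^\ep-g^\ep)\cdot\sigma_{\alpha\beta}\left(\tfrac x\ep\right),
\]
the second derivatives of $v_p$ cancelling by antisymmetry. By~\eqref{e.energy} and~\eqref{e.H2}, this quantity is $O(\ep^{1/2})$, and so is $\int_\Omega(\nabla v_p\otimes g^\ep):H(\frac x\ep)$. Moreover,
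\[
-\sum_p(\nabla v_p\otimes u^\ep):\bar\a^*p=-u^\ep\cdot\big(\nabla\cdot(\bar\a^*\nabla v)\big)=u^\ep\cdot f.
\]
Thus~\eqref{e.step1} becomes
\begin{equation}
\label{e.dualeps}
\int_\Omega u^\ep\cdot f=\sum_p\int_\dO v_p(x)K_p\left(x,\tfrac x\ep\right)+O(\ep^{1/2}).
\end{equation}

\smallskip

\emph{Step 3.} We compare with the homogenized problem. On $\dO$ we have $\nabla v=n\otimes\partial_nv$. Green's formula and~\eqref{e.gbar}, with $z=\partial_nv(x)$, give
\[
\int_\Omega\bar u\cdot f=\int_\dO\nabla v:\bar\a(n\otimes\bar g)=\sum_p\int_\dO v_pK_{p,0}.
\]
Subtracting this from~\eqref{e.dualeps} leaves only the nonzero modes:
\[
\int_\Omega(u^\ep-\bar u)\cdot f=\sum_p\sum_{k\neq0}\int_\dO e^{2\pi ik\cdot x/\ep}K_{p,k}\,v_p+O(\ep^{1/2}).
\]
Multiplication by a $C^{0,3/4}$ function is bounded on $H^{1/2}(\dO)$. This is seen from the Gagliardo seminorm, since $|x-x'|^{3/2-d}$ is integrable over $x'\in\dO$, uniformly in $x$. By~\eqref{e.H2}, we therefore have $\|K_{p,k}v_p\|_{H^{1/2}(\dO)}\leq C\|K_{p,k}\|_{C^{0,3/4}(\dO)}$.

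We apply Proposition~\ref{p.osc} with $\xi=k/|k|$ and $s=\ep/(2\pi|k|)$. Since $\E$ is increasing, Lemma~\ref{l.K} yields
\[
\left|\int_\Omega(u^\ep-\bar u)\cdot f\right|
\leq C\E(\ep)^{1/2}\sum_p\sum_{k\neq0}\|K_{p,k}\|_{C^{0,3/4}(\dO)}+C\ep^{1/2}\leq C\E(\ep)^{1/2}.
\]
Taking the supremum over $f$ completes the proof.
\end{proof}

\begin{remark}[Sharpness of the rate]
\label{r.sharp}
For the Laplacian and any nonconstant scalar $g=g(y)$, the lower bound $\|u^\ep-\bar u\|^q_{L^q(\Omega)}\geq c\ep$ for small $\ep$ is proved in~\cite{ASS}. So~\eqref{e.main} is sharp for $d\geq3$.

For $d=q=2$ the logarithm is needed. Take the Laplacian in the unit disk and $g=e^{2\pi iy_1}\in\mathbb C\simeq\R^2$, so that $\bar u=0$. With $\Lambda:=2\pi/\ep$, the Fourier coefficients of the boundary values are $i^jJ_j(\Lambda)$, where $J_j$ is the Bessel function. Thus
\[
\|u^\ep\|_{L^2(\Omega)}^2=\pi\sum_{j\in\Z}\frac{J_j(\Lambda)^2}{1+|j|}.
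\]
By stationary phase,
\[
J_j(\Lambda)=\left(\tfrac2{\pi\Lambda}\right)^{1/2}\cos\left(\Lambda-\tfrac{j\pi}2-\tfrac\pi4\right)+O\big((1+j^2)\Lambda^{-1}\big).
\]
For large $\Lambda$ and $0\leq j\leq\Lambda^{1/8}$, this gives $J_j(\Lambda)^2+J_{j+1}(\Lambda)^2\geq c\Lambda^{-1}$. Hence $\|u^\ep\|_{L^2(\Omega)}^2\geq c\ep|\log\ep|$.

The exponent $\frac12$ in $d=2$ was regarded as optimal in~\cite{AKMP,SZ1} because it matches the upper bound of~\cite{ASS}. That bound is deduced from an estimate in $L^1$, and Theorem~\ref{t.main} shows that it is not sharp for $q\geq2$.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{ASS}
H.~Aleksanyan, H.~Shahgholian, and P.~Sj\"olin.
Applications of Fourier analysis in homogenization of the Dirichlet problem: $L^p$ estimates.
\emph{Arch. Ration. Mech. Anal.}, 215(1):65--87, 2015.

\bibitem{AKMP}
S.~Armstrong, T.~Kuusi, J.-C. Mourrat, and C.~Prange.
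Quantitative analysis of boundary layers in periodic homogenization.
\emph{Arch. Ration. Mech. Anal.}, 226(2):695--741, 2017.

\bibitem{AL}
M.~Avellaneda and F.-H. Lin.
Compactness methods in the theory of homogenization.
\emph{Comm. Pure Appl. Math.}, 40(6):803--847, 1987.

\bibitem{BLP}
A.~Bensoussan, J.-L. Lions, and G.~Papanicolaou.
\emph{Asymptotic analysis for periodic structures}.
North-Holland, Amsterdam, 1978.

\bibitem{FZ}
W.~M. Feldman and Y.~P. Zhang.
Continuity properties for divergence form boundary data homogenization problems.
\emph{Anal. PDE}, 12(8), 2019. arXiv:1801.10604.

\bibitem{GVM1}
D.~G\'erard-Varet and N.~Masmoudi.
Homogenization in polygonal domains.
\emph{J. Eur. Math. Soc.}, 13(5):1477--1503, 2011.

\bibitem{GVM2}
D.~G\'erard-Varet and N.~Masmoudi.
Homogenization and boundary layers.
\emph{Acta Math.}, 209(1):133--178, 2012.

\bibitem{Gr}
G.~Griso.
Error estimates in periodic homogenization with a non-homogeneous Dirichlet condition.
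arXiv:1308.4110, 2013.

\bibitem{KLS}
C.~E. Kenig, F.~Lin, and Z.~Shen.
Periodic homogenization of Green and Neumann functions.
\emph{Comm. Pure Appl. Math.}, 67(8):1219--1262, 2014.

\bibitem{M}
S.~Moskow.
A cell problem for the boundary density and approximation of boundary correctors in homogenization theory.
arXiv:2610.17026, 2026.

\bibitem{MV}
S.~Moskow and M.~Vogelius.
First-order corrections to the homogenised eigenvalues of a periodic composite medium. A convergence proof.
\emph{Proc. Roy. Soc. Edinburgh Sect. A}, 127(6):1263--1299, 1997.

\bibitem{MT}
F.~Murat and L.~Tartar.
$H$-convergence.
In \emph{Topics in the mathematical modelling of composite materials}, pages 21--43. Birkh\"auser, Boston, 1997.

\bibitem{NWXZ}
W.~Niu, Y.~Wang, Y.~Xu, and J.~Zhuge.
Quantitative estimates in quasiperiodic elliptic homogenization with arbitrary frequencies.
arXiv:2611.39294, 2026.

\bibitem{P}
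C.~Prange.
Asymptotic analysis of boundary layer correctors in periodic homogenization.
\emph{SIAM J. Math. Anal.}, 45(1):345--387, 2013.

\bibitem{SZ1}
Z.~Shen and J.~Zhuge.
Boundary layers in periodic homogenization of Neumann problems.
\emph{Comm. Pure Appl. Math.}, 71, 2018. arXiv:1610.05273.

\bibitem{SZ2}
Z.~Shen and J.~Zhuge.
Regularity of homogenized boundary data in periodic homogenization of elliptic systems.
\emph{J. Eur. Math. Soc.}, 22(9):2751--2776, 2020.

\bibitem{Z}
J.~Zhuge.
Homogenization and boundary layers in domains of finite type.
\emph{Comm. Partial Differential Equations}, 43, 2018. arXiv:1612.05383.

\end{thebibliography}

\end{document}
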